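\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{definition}{Definition}[section]
\newtheorem{Theorem}[definition]{Theorem}
\newtheorem{Proposition}[definition]{Proposition}
\newtheorem{Lemma}[definition]{Lemma}
\newtheorem{Corollary}[definition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\newtheorem{exm}[definition]{Example}
\setlist[enumerate,1]{label=(\roman*),leftmargin=2.5em}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\G}{\mathcal G}
\newcommand{\Q}{\mathcal Q}
\newcommand{\RR}{\mathcal R}
\newcommand{\E}{\mathcal E}
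\newcommand{\low}[1]{\underline{#1}}
\newcommand{\kk}{\underline{\mathbf k}}

\title{The Hawking--Penrose singularity theorem for Lipschitz metrics\\ with branching geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Hawking--Penrose theorem, including the Galloway--Senovilla version for trapped submanifolds of higher codimension, for locally Lipschitz Lorentzian metrics. The theorem was known for causal $C^1$-spacetimes whose maximising causal geodesics do not branch. We make no assumption on branching, so the result is new for $C^1$-metrics as well, and we only require chronology. The proof has two main steps. A Kaluza--Klein lift turns a given maximiser into the only causal curve between its endpoints, without changing the curvature along it. A segment inequality for null geodesics then provides approximating geodesics of smooth metrics along which the regularisation error is small in the mean. We also obtain Penrose's theorem for locally Lipschitz metrics.

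\vskip 1em
\noindent\emph{Keywords:} Singularity theorems, Lipschitz metrics, geodesic branching, segment inequality

\medskip
\noindent\emph{MSC2020:} 83C75, 53C50, 53B30
\end{abstract}

\section{Introduction}\label{sec:intro}

The incompleteness theorems of Penrose \cite{P65} and Hawking, and their refinement by Hawking and Penrose \cite{HP}, concern metrics of class $C^2$. They leave open that a spacetime avoids incompleteness by a harmless loss of differentiability, a possibility that Hawking and Ellis wished to exclude \cite[Sec.\ 8.4]{HE}. A natural class in which to exclude it is that of locally Lipschitz metrics. It contains thin shells and impulsive gravitational waves, and below it basic parts of causality theory fail \cite{CG}.

\medskip

The Hawking--Penrose theorem, together with its extension to trapped submanifolds of any codimension \cite{GS}, was proved for $C^{1,1}$-metrics in \cite{GGKS}. Graf \cite{G20} established the theorems of Hawking and of Penrose in regularity $C^1$. The work closest to ours is that of Kunzinger, Ohanyan, Schinnerl and Steinbauer \cite{KOSS}, who obtained the Hawking--Penrose theorem for causal $C^1$-spacetimes under an extra hypothesis: no maximising causal geodesic may branch. Their conclusion is thus an alternative between incompleteness and branching.

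There has since been progress on neighbouring questions. The $C^1$-splitting theorem of \cite{BGMOS} needs no assumption on branching, but concerns timelike lines in globally hyperbolic spacetimes. Hawking's theorem has been proved for Lipschitz metrics by Calisti, Graf, Hafemann, Kunzinger and Steinbauer \cite{CGHKS}, and for H\"older metrics with $L^p$-curvature in \cite{KRSV}. Penrose's theorem is known for Finsler spacetimes of horizontal regularity $C^1$ \cite{EMOO}, and for continuous metrics under a synthetic energy condition and a non-branching assumption \cite{CMM}. The Lipschitz versions of the Penrose and Hawking--Penrose theorems are raised as open problems in \cite[Sec.\ 1]{CGHKS}, where the second is singled out as particularly difficult.

\medskip

Here we prove both. Theorem \ref{thm:main} improves \cite[Thm.\ 6.3]{KOSS} in three respects: the metric need only be locally Lipschitz, the non-branching hypothesis is removed, and causality is weakened to chronology. The incomplete geodesic that we find is moreover maximising. Penrose's theorem is Theorem \ref{thm:penrose}. Three difficulties have to be overcome.
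\begin{enumerate}
\item[(a)] Genericity holds at one point of one given geodesic. If geodesics branch, the maximisers of smooth approximating metrics may follow another branch and miss this point.
\item[(b)] The error in the regularised energy conditions tends to zero in $L^1_{\mathrm{loc}}$ but not uniformly, so it need not be small along a given curve or light cone.
\item[(c)] The Christoffel symbols are defined only almost everywhere.
\end{enumerate}

The energy conditions do not prevent branching (Example \ref{ex:branch}). To deal with (a), we associate with a maximiser $\gamma$ the metric $g+(dz+\phi\,dx^0)^2$ in one more dimension, where $x^0$ is a time function near $\gamma$ and $\phi\ge0$ vanishes exactly on $\gamma$. Then $\gamma$ lifts to a null curve which is the only causal curve between its endpoints, and the curvature changes by terms that contain no second derivatives of $g$. Metrics of this form are classical in Kaluza--Klein theory, and the product $M\times\R$ is used in \cite{Min} to translate questions on length into causality theory. What we add is the use of the gauge potential as a penalty that selects one branch. This treats timelike and null maximisers alike and requires no causality condition.

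For (b) we average over a family of geodesics. This is the idea of the segment inequality of Cheeger and Colding \cite{CC}, whose timelike version \cite{GKOS} underlies \cite{CGHKS}. The latter paper suggests looking for a null version, and Lemma \ref{lem:segment} provides one.

Concerning (c), geodesics are understood in the sense of Filippov, as in \cite{St14,LLS}. In line with \cite{G20,KOSS}, completeness means that all inextendible causal geodesics are complete. An incomplete timelike geodesic has an end of finite proper time, and for $g\in C^1$ all notions are the usual ones. If $g$ is merely Lipschitz, a null curve may have several inequivalent geodesic parametrisations, and our theorems assert that one of them is incomplete. See \cite{BGG} for a discussion of affine parameters in low regularity.

\medskip

Section \ref{sec:curv} sets up the curvature conditions. Section \ref{sec:branching} contains the two main steps and combines them in Proposition \ref{prop:approx}. This is applied to lines in Section \ref{sec:lines} and to trapped submanifolds and points in Section \ref{sec:initial}. The singularity theorems follow in Section \ref{sec:main}. Two appendices supply the causality theory and the coordinates that we use.

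\medskip

We end with our conventions. A \emph{Lipschitz spacetime} $(M,g)$ is a smooth connected manifold of dimension $n\ge3$ with a time oriented, locally Lipschitz metric of signature $(-,+,\dots,+)$. We fix a smooth complete Riemannian metric $h$. Causal curves are locally Lipschitz and future directed unless stated otherwise. The symbols $\ll$, $\le$, $I^\pm$, $J^\pm$ have their usual meaning, $L$ is Lorentzian length and $d_g$ is the time separation. A \emph{line} is an inextendible causal curve whose compact segments are maximising. A \emph{null $S$-ray} is a future inextendible causal curve that starts on the set $S$ and does not meet $I^+(S)$. Such a curve is achronal, hence maximising. We put $R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$ and $\II(V,W)=\mathrm{nor}\,\nabla_VW$. The known facts (C1)--(C3) listed in Appendix \ref{app:caus} are used throughout. In particular, maximisers are $C^1$-curves when parametrised by $h$-arclength.

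\section{Distributional curvature of Lipschitz spacetimes}\label{sec:curv}

\subsection{Connection and curvature of Lipschitz metrics}

In a chart, the Christoffel symbols $\Gamma[g]$ form a locally bounded measurable function with values in the symmetric bilinear maps $\R^n\times\R^n\to\R^n$. Let
\[
\G(x):=\bigcap_{r>0}\ \bigcap_{|Z|=0}\overline{\mathrm{co}}\ \Gamma[g]\big(B_r(x)\setminus Z\big),
\]
where $Z$ runs through the Lebesgue null sets. The sets $\G(x)$ are nonempty, compact and convex. The map $\G$ is locally bounded, has closed graph, and transforms like Christoffel symbols under a change of chart.

\begin{definition}(Geodesics and parallel fields)\label{def:geod}

\noindent A \emph{geodesic} is a $C^{1,1}_{\mathrm{loc}}$-curve $\gamma$ with $g(\dot\gamma,\dot\gamma)$ constant such that, for almost every $t$, there is $\Gamma\in\G(\gamma(t))$ with $\ddot\gamma=-\Gamma(\dot\gamma,\dot\gamma)$. Locally Lipschitz vector fields $E_1,\dots,E_l$ along $\gamma$ are \emph{parallel} if all scalar products among $\dot\gamma,E_1,\dots,E_l$ are constant and $\Gamma$ can be chosen so that also $\dot E_i=-\Gamma(\dot\gamma,E_i)$ for all $i$. A causal geodesic is \emph{incomplete} if it is inextendible to the future or to the past and its parameter is bounded in that direction.
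\end{definition}

Thus geodesics are the Filippov solutions of the geodesic equation that have constant speed.

\begin{remark}\label{rem:closure}
We will use the standard closure property of differential inclusions. Suppose that equi-Lipschitz curves $y_k$ converge uniformly to $y$ and that, for almost every $t$, all accumulation points of $\dot y_k(t)$ lie in a closed convex set $D(t)$. Then $\dot y(t)\in D(t)$ almost everywhere. Indeed, $\dot y_k\to\dot y$ weakly in $L^2_{\mathrm{loc}}$, and Mazur's lemma applies.
\end{remark}

The Riemann tensor with lowered indices is a tensor distribution \cite{GT,LM}. In a chart,
\begin{equation}\label{eq:Rm}
\Rm[g]=\mathcal L(\partial^2g)+\mathcal B(g,\partial g),
\end{equation}
where $\mathcal L$ is linear with constant coefficients and $\mathcal B$ is smooth. The Ricci tensor is the contraction of $\Rm[g]$ with $g^{-1}$, where $a\,\partial f:=\partial(af)-f\,\partial a$ for Lipschitz $a$ and bounded $f$.

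\subsection{Regularisation}

Fix a locally finite partition of unity $(\zeta_\alpha)$ with each $\zeta_\alpha$ compactly supported in a chart, and a standard mollifier $\rho_\eps\ge0$ supported in $B_\eps(0)$. For a tensor distribution $\mathcal T$ put
\[
\mathcal T_\eps:=\sum_\alpha\zeta_\alpha\cdot(\mathcal T*_\alpha\rho_\eps),
\]
where $*_\alpha$ is componentwise convolution in the chart with index $\alpha$. Near any compact set, $g_\eps$ is a smooth Lorentzian metric for small $\eps$. We write $a_\eps\approx b_\eps$ if $a_\eps-b_\eps$ is locally bounded, uniformly for small $\eps$, and tends to zero almost everywhere. It then tends to zero in $L^1_{\mathrm{loc}}$.

The estimate for the Ricci tensor in the next lemma is essentially \cite[Prop.\ 3.1]{CGHKS}. We include a proof because our smoothing is slightly different and we also need the Riemann tensor.

\begin{Lemma}\label{lem:reg}
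Let $(M,g)$ be a Lipschitz spacetime.
\begin{enumerate}
\item Locally $g_\eps-g=O(\eps)$ and $\partial g_\eps\approx\partial g$. If $x_k\to x$ and $\eps_k\to0$, then all accumulation points of $\Gamma[g_{\eps_k}](x_k)$ lie in $\G(x)$.
\item The continuous functions
$\E_\eps:=\|\Rm[g_\eps]-\Rm[g]_\eps\|_h+\|\Ric[g_\eps]-\Ric[g]_\eps\|_h$
satisfy $\E_\eps\approx0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $g^\alpha_\eps:=g*_\alpha\rho_\eps$. In every chart $g^\alpha_\eps-g=O(\eps)$ and $\partial g^\alpha_\eps\approx\partial g$. Since the derivatives of $\sum\zeta_\alpha$ vanish,
\begin{equation}\label{eq:patch}
\partial g_\eps=\sum\zeta_\alpha\,\partial g_\eps^\alpha+O(\eps),\qquad \partial^2g_\eps\approx\sum\zeta_\alpha\,\partial^2g^\alpha_\eps .
\end{equation}
In particular $\Gamma[g_\eps]=\sum\zeta_\alpha\Gamma[g^\alpha_\eps]+O(\eps)$. In the chart $\alpha$ we have $\Gamma[g_\eps^\alpha]=\Gamma[g]*\rho_\eps+O(\eps)$. So the accumulation points of $\Gamma[g^\alpha_{\eps_k}](x_k)$ lie in $\G(x)$, in this and hence in any chart. As $\G(x)$ is convex, (i) follows.

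By \eqref{eq:Rm} and \eqref{eq:patch}, $\Rm[g_\eps]\approx\sum\zeta_\alpha\Rm[g^\alpha_\eps]$. Since $\mathcal L$ commutes with convolution, $\Rm[g_\eps^\alpha]\approx\Rm[g]*_\alpha\rho_\eps$. Hence $\Rm[g_\eps]\approx\Rm[g]_\eps$. After contracting this with $g_\eps^{-1}$, it remains to show that
\[
a_\eps\,(\partial f*\rho_\eps)\approx(a\,\partial f)*\rho_\eps,
\]
where $f$ is a component of $\partial g$, and $a$, $a_\eps$ are corresponding components of $g^{-1}$, $g_\eps^{-1}$. At $x$, the difference of the two sides is $\int k_\eps(x,y)f(y)\,dy$ with
\[
k_\eps(x,y)=\big(a_\eps(x)-a(y)\big)(\partial\rho_\eps)(x-y)+\partial a(y)\,\rho_\eps(x-y).
\]
We have $|k_\eps|\le C\eps^{-n}$ and $\int k_\eps(x,y)\,dy=0$. So the difference is at most $C\eps^{-n}\int_{B_\eps(x)}|f(y)-f(x)|\,dy$, which is bounded and tends to zero at the Lebesgue points of $f$.
\end{proof}

\subsection{Energy conditions}

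The null energy condition of \cite{G20} and the genericity condition of \cite{KOSS} require a distributional inequality to persist under small perturbations of the vector fields. We express all such conditions by one notion. Put
\[
\RR_l(X,V_1,\dots,V_l):=\sum_{i=1}^lg(R(V_i,X)X,V_i),\qquad \Ric(X):=\Ric(X,X),
\]
and let $\Q$ stand for one of $\Ric$, $\RR_l$, $-\RR_l$. The argument of $\Q$ is a tuple of vectors, that is, an element of $TM\oplus\dots\oplus TM$.

\begin{definition}(Lower values)\label{def:low}

\noindent The \emph{lower value} $\low\Q(w)\in[-\infty,\infty]$ at a tuple $w$ is the supremum of all $c\in\R$ for which $w$ has a neighbourhood $\mathcal O$ with the following property: $\Q(W)\ge c$ in the sense of distributions for every tuple $W$ of smooth local vector fields with values in $\mathcal O$.
\end{definition}

The function $\low\Q$ is lower semicontinuous and has the same homogeneity as $\Q$. For $g\in C^2$ it equals $\Q$.

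\begin{definition}(Energy and genericity conditions)\label{def:ec}

\noindent The \emph{timelike} (resp.\ \emph{null}) \emph{energy condition} holds if $\low\Ric(u)\ge0$ for all timelike (resp.\ null) vectors $u$. A causal vector $u$ is \emph{generic} if $\low\Ric(u)>0$, or if there is $v\perp u$ such that $\low\Q(u,v)>0$ for $\Q=\RR_1$ or for $\Q=-\RR_1$. The \emph{genericity condition} holds along a causal $C^1$-curve if one of its tangent vectors is generic.
\end{definition}

The vector $v$ cannot be a multiple of $u$, because $\RR_1(X,\lambda X)=0$. So $g(v,v)>0$.

\begin{remark}\label{rem:compare}
These conditions follow from the ones in \cite{G20,KOSS,CGHKS}. If $\Ric(X,X)\ge0$ for all smooth timelike $X$, take for $\mathcal O$ the set of timelike vectors. The null energy condition, in the form of \cite[Lem.\ 2.13]{KOSS}, provides for each null $u$ and each $\delta>0$ a neighbourhood $\mathcal O$ that works for $c=-\delta$. The genericity condition \cite[Def.\ 2.15, Rem.\ 2.16]{KOSS} gives $\low{\RR_1}(\dot\gamma(t_0),v)\ge c>0$ for some $v\perp\dot\gamma(t_0)$.
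\end{remark}

\begin{Lemma}\label{lem:transfer}
Suppose that $\low\Q>c$ on a compact set of tuples. Then there is $C$ such that
\[
\Q[g_\eps](w)\ge c-C\,\E_\eps(x)
\]
for all small $\eps$ and all $w$ in a fixed neighbourhood of this set, where $x$ is the base point of $w$.
\end{Lemma}

\begin{proof}
By compactness it suffices to work near one tuple $w_0$, with base point $x_0$. Let $\mathcal O$ be as in Definition \ref{def:low}. Only those $\alpha$ with $x_0\in\operatorname{supp}\zeta_\alpha$ matter. Extend $w$ to a tuple $W$ with constant components in the chart $\alpha$. For $w$ near $w_0$, the values of $W$ on a fixed ball about $x_0$ lie in $\mathcal O$. Hence $(\Q*_\alpha\rho_\eps)(w)=(\Q(W)*_\alpha\rho_\eps)(x)\ge c$ for small $\eps$. Summing with weights $\zeta_\alpha(x)$ gives $\Q[g]_\eps(w)\ge c$, and the claim follows from the definition of $\E_\eps$.
\end{proof}

\section{Branching}\label{sec:branching}

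A geodesic branches, in the sense of \cite[Def.\ 3.1]{KOSS}, if a second geodesic follows it for a while and then leaves it. This can happen to maximisers even when the energy conditions hold.

\begin{exm}\label{ex:branch}
For $x=(s,y)\in\R\times\R^3$ with $s>0$ put $\varrho:=(s^3+|y|^2)^{1/2}$ and $H_0:=s^{5/2}\varrho^{-1/2}$, and let $H_0:=0$ for $s\le0$. Then $|\nabla H_0|\le C(s^{1/4}+s^{3/4})$ for $s>0$, so $H_0\in C^1(\R^4)$. Also $\Delta H_0\le C(s/\varrho)^{1/2}-\frac14(s/\varrho)^{5/2}$ is bounded above for $s>0$. Hence $H:=H_0-a|x|^2$ satisfies $\Delta H\le-2$ in distributions for large $a$. The $C^1$-metric
\[
g=-2\,du\,dv+H(x)\,du^2+|dx|^2
\]
on $\R^6$ has $\Ric=-\frac12\Delta H\,du^2\ge du^2$. A timelike curve, parametrised by $u$, satisfies $2\dot v>|\dot x|^2-a|x|^2$. By Wirtinger's inequality, the null geodesic $\{v=0,\ x=0\}$ is therefore maximising on $u$-intervals of length $\pi/\sqrt a$. It branches at each of its points, because the equations $y=0$, $\dot v=\dot s^2=s^{7/4}-as^2$ describe null geodesics that leave $s=0$ at any prescribed value of $u$.
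\end{exm}

From now on let $\gamma$ be a maximising causal curve from $p$ to $q$, defined on a compact interval. By Lemma \ref{lem:tube} we may pull back $g$, $g_\eps$ and $\E_\eps$ by a local diffeomorphism and assume that $\gamma$ lies in an open set $U\subseteq\R^n$ on which $dx^0$ is positive on future causal vectors. The lifted curve is still maximising, and we do not distinguish it from $\gamma$.

Choose a smooth $\phi\ge0$ on $U$ whose zero set is the image of $\gamma$. After squaring $\phi$, its first and second derivatives vanish there as well. On $\hat U:=U\times\R$, with last coordinate $z$ and projection $\pi:\hat U\to U$, define
\begin{equation}\label{eq:KK}
A:=\phi\,dx^0,\qquad\hat g:=g+(dz+A)^2,\qquad \hat g_\eps:=g_\eps+(dz+A)^2 .
\end{equation}
Causal vectors of $\hat g$ project to causal vectors of $g$, and we time orient $\hat g$ accordingly. Let $\hat\gamma$ be the lift of $\gamma$ whose $z$-coordinate is the $g$-length measured from $p$. It is a $\hat g$-null $C^1$-curve from $\hat p:=(p,0)$ to $\hat q:=(q,L(\gamma))$.

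\begin{Lemma}\label{lem:twist}
The metrics \eqref{eq:KK} have the following properties.
\begin{enumerate}
\item Along a $\hat g$-causal curve with projection $\sigma$, the coordinate $z$ increases by at most $L(\sigma)-\int_\sigma A$. Up to parametrisation, $\hat\gamma$ is the only $\hat g$-causal curve from $\hat p$ to $\hat q$.
\item On compact sets, the differences
\[
\Gamma[\hat g_\eps]-\Gamma[g_\eps+dz^2],\qquad \Rm[\hat g_\eps]-\pi^*\Rm[g_\eps],\qquad\Ric[\hat g_\eps]-\pi^*\Ric[g_\eps]
\]
are bounded by $C(|\phi|+|\partial\phi|+|\partial^2\phi|)$, with $C$ independent of small $\eps$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(i) Causality implies $\dot z+A(\dot\sigma)\le\sqrt{-g(\dot\sigma,\dot\sigma)}$, which gives the first claim. For a curve from $\hat p$ to $\hat q$ we get
\[
L(\gamma)+\int_\sigma\phi\,dx^0\le L(\sigma)\le L(\gamma).
\]
So $\phi$ vanishes on $\sigma$. As $x^0$ increases strictly along both curves, $\sigma$ is a reparametrisation of $\gamma$. The bound on $\dot z$ must then be an equality almost everywhere.

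(ii) The first difference is as claimed because $\partial g_\eps$ is bounded. For the other two let $F:=dA$ and use the frame consisting of the horizontal fields $\partial_a-A_a\partial_z$ and the vertical field $\partial_z$. It does not depend on $\eps$. We apply the Kaluza--Klein formulae, that is, O'Neill's equations \cite{ON66} for the submersion $\pi$. The purely horizontal components of $\Rm[\hat g_\eps]$ differ from those of $\Rm[g_\eps]$ by a quadratic expression in $F$. The components with one vertical index are $\pm\frac12\nabla^{g_\eps}_cF_{ab}$, and the nonzero ones with two vertical indices are $\pm\frac14g_\eps^{cd}F_{ac}F_{bd}$. Since $\Gamma[g_\eps]$ is bounded, the estimate for $\Rm$ follows. In this frame $\hat g_\eps$ has the matrix $g_\eps\oplus1$, so contraction gives the estimate for $\Ric$.
\end{proof}

The next lemma is our null segment inequality. It approximates a causal curve with a uniqueness property as in (i) by null geodesics along which a given error is small.

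\begin{Lemma}\label{lem:segment}
Let $V\subseteq\R^N$, $N\ge3$, be open and let $K\subseteq V$ be compact. Let $G_\eps$ be smooth Lorentzian metrics on $V$ with uniformly bounded first derivatives. Assume that they converge uniformly to a time oriented Lorentzian metric $G$ for which $dx^0$ is positive on future causal vectors. Let $\xi$ be a smooth $G$-spacelike immersion of a neighbourhood of $0\in\R^j$, $0\le j\le N-2$, and let $T\in\R^N$ be future timelike at $\xi(0)$. For $r_0>0$ put
\[
\Sigma_c:=\{\xi(y)+cT:|y|\le r_0\},\qquad P:=\bigcup_{0\le c\le r_0}\Sigma_c .
\]
Let $\beta\subseteq K^\circ$ be a causal $C^1$-curve, parametrised by $x^0$, from $\xi(0)$ to a point $x_*\neq\xi(0)$. Assume:
\begin{enumerate}
\item[(a)] For some $r_0$, $\beta$ is the only $G$-causal curve in $K$ from $P$ to $x_*$.
\item[(b)] $\Ric[G_\eps](v,v)$ is bounded below, uniformly for small $\eps$ and for $v$ in a neighbourhood of the set of tangent vectors of $\beta$.
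\item[(c)] $f_\eps\ge0$ are uniformly bounded continuous functions on $K$ with $\int_Kf_\eps\to0$.
\end{enumerate}
Then for each $\delta>0$ and all sufficiently small $\eps$ there is a $G_\eps$-null geodesic $\sigma:[0,1]\to K^\circ$ such that
\begin{enumerate}
\item $\sigma(0)=\xi(y)+cT$ with $|y|<\delta$ and $0\le c<\delta$, the point $\sigma(1)$ is within $\delta$ of $x_*$, and $\sigma$ stays within $\delta$ of $\beta$,
\item $\sigma$ is normal to $\Sigma_c$ and contains no focal point of $\Sigma_c$,
\item $\int_0^1f_\eps(\sigma(t))\,dt<\delta$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Throughout, $\eps$ is small and constants do not depend on it. On $K$ we have $|v|\le C\,dx^0(v)$ for future $G_\eps$-causal $v$, so causal curves parametrised by $x^0$ are equi-Lipschitz. We decrease $r_0$, which preserves (a), until the following holds:
\begin{itemize}
\item The map $(y,c)\mapsto\xi(y)+cT$ embeds $\{|y|\le r_0,\ |c|\le r_0\}$ into $K^\circ\setminus\{x_*\}$.
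\item On its image, $T$ is $G_\eps$-timelike and the $\Sigma_c$ are $G_\eps$-spacelike.
\item No nonconstant $G_\eps$-causal curve in $K$ has both ends on the same $\Sigma_c$.
\end{itemize}
For the last point, note that such a curve has Euclidean length $O(r_0)$. Its chord therefore lies in an arbitrarily slight widening of the causal cone at $\xi(0)$, whereas the chords of $\Sigma_c$ are almost tangent to $\Sigma_0$ at $\xi(0)$. We may assume that $\delta<r_0$ and that the $\delta$-neighbourhood of $\beta$ lies in $K^\circ$.

\emph{Step 1: Localisation.} Consider $G_{\eps_k}$-causal curves in $K$ from $P$ to points $x_k\to x_*$, where $\eps_k\to0$, and parametrise them by $x^0$. Their uniform limits are $G$-causal by Remark \ref{rem:closure}, so by (a) they converge to $\beta$. Suppose that they are geodesics. Denoting derivatives with respect to $x^0$ by primes and affine ones by dots, we have
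\begin{equation}\label{eq:param}
\sigma''=-\Gamma(\sigma',\sigma')+\Gamma^0(\sigma',\sigma')\sigma',\qquad(\log\dot\sigma^0)'=-\Gamma^0(\sigma',\sigma').
\end{equation}
The right hand sides are uniformly bounded. So the convergence is in $C^1$, and for the affine parametrisation on $[0,1]$ the component $\dot\sigma^0$ is bounded above and away from zero. Consequently $x_*$ has a neighbourhood $W$, disjoint from $P$, with the following property for all small $\eps$. Every $G_\eps$-causal curve $\sigma:[0,1]\to K$ from $P$ to $W$ satisfies (i), and if it is a geodesic then, by (b),
\begin{equation}\label{eq:ricC}
\Ric[G_\eps](\dot\sigma,\dot\sigma)\ge-C .
\end{equation}
The metric $G$ is locally Lipschitz. By (C1), some piecewise smooth $G$-timelike curve in $K^\circ$ joins $\xi(0)$ to an interior point of $W$. Varying its last piece, we find a closed ball $Z\subseteq W$, \emph{independent of $\eps$}, all of whose points are reached from $\xi(0)$ by $G_\eps$-timelike curves in $K^\circ$.

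\emph{Step 2: Optimal curves.} Fix $\eps$. For $x\in Z$ let $c_\eps(x)$ be the largest $c\in[0,r_0]$ such that a $G_\eps$-causal curve in $K$ joins $\Sigma_c$ to $x$, and call the curves that realise it \emph{optimal}. By compactness the maximum exists and is upper semicontinuous in $x$. By Step 1, an optimal curve lies in $K^\circ$ and starts at a point with $|y|,c<r_0$. No timelike curve in $K^\circ$ joins this $\Sigma_c$ to $x$, since otherwise $c$ could be increased. By \cite[Thm.\ 10.51]{ON83}, an optimal curve is therefore a null pregeodesic normal to $\Sigma_c$ with no focal point before $x$.

Let $\mathcal N$ be the set of all future null normals $w$ to the $\Sigma_c$ at points with $|y|,|c|<r_0$, and write $c(w)$ for the corresponding value of $c$. This is a manifold of dimension $j+1+(N-j-1)=N$. Put $\Phi_t(w):=\sigma_w(t):=\exp^{G_\eps}(tw)$. Let $\mathcal A\subseteq\mathcal N$ be the Borel set of those $w$ for which $\sigma_w|_{[0,1]}$ is an optimal curve ending in $Z$. Then $\Phi_1(\mathcal A)=Z$.

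We claim that $\Phi_t$ is injective on $\mathcal A$ for $0<t<1$. Let $\sigma_w(t)=\sigma_{w'}(t)$ with $c(w)\ge c(w')$. Following $\sigma_w$ up to $t$ and $\sigma_{w'}$ afterwards gives a causal curve from $\Sigma_{c(w)}$ to $\sigma_{w'}(1)$. Hence $c(w)=c(w')$, and this curve is optimal and has no corner. So one of the arcs $\sigma_w([0,t])$, $\sigma_{w'}([0,t])$ contains the other. Both start on $\Sigma_{c(w)}$, so they coincide by the choice of $r_0$, and $w=w'$.

\emph{Step 3: The Jacobian.} Fix a smooth positive density $\mu$ on $\mathcal N$, and let $J_t\ge0$ be the Jacobian of $\Phi_t$ with respect to $\mu$ and $\vol_\eps:=\vol_{G_\eps}$. Let $w\in\mathcal A$. Tangent vectors to $\mathcal N$ at $w$ correspond to Jacobi fields along $\sigma=\sigma_w$. The radial vector gives $t\dot\sigma$. A further $N-2$ vectors tangent to $\{c=c(w)\}$ give $\Sigma_c$-Jacobi fields orthogonal to $\dot\sigma$. Let $\mathcal Y(t)$ be their matrix in a parallel orthonormal frame of $\dot\sigma^\perp/\R\dot\sigma$. A last vector, with $dc=1$, gives a field $Y$ for which $G_\eps(Y,\dot\sigma)$ is constant, since the variation is through null geodesics. This constant is $G_\eps(T,w)\ne0$. It follows that
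\[
J_t(w)=\lambda(w)\,t\,|\det\mathcal Y(t)|
\]
for some $\lambda(w)>0$. For $t>0$ this vanishes exactly at the focal points. On $(0,1)$ the expansion $\theta=\frac{d}{dt}\log|\det\mathcal Y|$ satisfies $\dot\theta\le-\theta^2/(N-2)+C$, by the Raychaudhuri equation and \eqref{eq:ricC}. Riccati comparison yields $\theta(t)\le(N-2)/t+\sqrt{(N-2)C}$. Integrating over $[t,1)$ we obtain
\begin{equation}\label{eq:jac}
J_1(w)\le C_1t^{1-N}J_t(w)\qquad(w\in\mathcal A,\ 0<t<1).
\end{equation}

\emph{Step 4: Averaging.} Choose $t_0\in(0,1)$ with $t_0\sup f_\eps<\delta/2$ for all $\eps$. By \eqref{eq:jac}, the injectivity of $\Phi_t$ and the area formula,
\[
\int_{\mathcal A}\Big(\int_{t_0}^1f_\eps(\sigma_w(t))\,dt\Big)J_1\,d\mu\le C_1t_0^{1-N}\int_Kf_\eps\,d\vol_\eps,
\qquad\int_{\mathcal A}J_1\,d\mu\ge\vol_\eps(Z).
\]
As $\eps\to0$, the first bound tends to zero by (c), while $\vol_\eps(Z)$ has a positive limit. So for small $\eps$ there is $w\in\mathcal A$ with $J_1(w)>0$ for which the inner integral is less than $\delta/2$. Then $\sigma_w$ satisfies (i)--(iii).
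\end{proof}

We now combine the two lemmas. The result takes the place of \cite[Prop.\ 3.4]{KOSS}, which is where that paper uses the non-branching assumption.

\begin{Proposition}(Approximation of maximisers)\label{prop:approx}

\noindent Let $\gamma$ be a maximising causal curve from $p$ to $q$ in a Lipschitz spacetime, with $\low\Ric(\dot\gamma)\ge0$. Then there are $\eps_k\to0$ and null geodesics $\sigma_k:[0,1]\to\hat U$ of $\hat g_k:=\hat g_{\eps_k}$ with the following properties.
\begin{enumerate}
\item The $\sigma_k$ converge in $C^1$ to a reparametrisation of $\hat\gamma$. Its projection $\gamma_*$ is a $g$-geodesic.
\item Let $E^k_1,\dots,E^k_l$ be $\hat g_k$-parallel along $\sigma_k$ and convergent at one parameter value. Along a subsequence, their projections converge uniformly to parallel fields $E_1,\dots,E_l$ along $\gamma_*$. If $\low\Q(\dot\gamma_*,E_1,\dots,E_l)\ge c$ on a compact interval $J$ (with $l=0$ for $\Q=\Ric$), then along this subsequence, for every continuous $\omega\ge0$,
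\[
\liminf_{k\to\infty}\int_J\omega\,\Q[\hat g_k](\dot\sigma_k,E^k_1,\dots,E_l^k)\,dt\ge c\int_J\omega\,dt .
\]
\item No point of $\sigma_k$ is conjugate to $\sigma_k(0)$.
\end{enumerate}
Suppose in addition that $S\ni p$ is a spacelike $C^2$-submanifold of dimension $1\le d\le n-2$ with $q\notin I^+(S)$. Let $\psi$ parametrise $S$ near $p=\psi(0)$, with $e_i:=\partial_i\psi(0)$ orthonormal. Then instead of (iii) we can achieve:
\begin{enumerate}
\item[(iii$'$)] $\sigma_k$ starts normally from a smooth spacelike submanifold $\Sigma^k$ of dimension $d+1$ and contains no focal point of it. There are orthonormal bases $e_1^k,\dots,e^k_{d+1}$ of $T_{\sigma_k(0)}\Sigma^k$ converging to $(e_1,0),\dots,(e_d,0),\partial_z$, and there is $\Gamma\in\G(p)$, such that
\[
\hat g_k\big(\dot\sigma_k(0),\II(e_i^k,e_i^k)\big)\to
\begin{cases}g\big(\dot\gamma_*(0),\partial_i^2\psi(0)+\Gamma(e_i,e_i)\big),&i\le d,\\ 0,&i=d+1.\end{cases}
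\]
\end{enumerate}
\end{Proposition}

\begin{proof}
We apply Lemma \ref{lem:segment} with $N=n+1$, $G_\eps=\hat g_\eps$, $\beta=\hat\gamma$ and $f_\eps=\E_\eps\circ\pi$. Here $K$ is a compact neighbourhood of $\hat\gamma$, the set $V\supseteq K$ is relatively compact in $\hat U$, and $T=(T_0,0)$ with $T_0$ future timelike at $p$. Hypothesis (c) is Lemma \ref{lem:reg}(ii). Hypothesis (b) follows from Lemma \ref{lem:transfer}, the boundedness of $\E_\eps$ and Lemma \ref{lem:twist}(ii). It remains to choose $\xi$ and check (a).

To obtain (iii), take $j=0$ and $\xi(0)=\hat p$. For small $c>0$, a causal curve from $\hat p+cT$ to $\hat q$ would project to a causal curve from $I^+(p)$ to $q$ of length at least $L(\gamma)$, by Lemma \ref{lem:twist}(i). This contradicts the maximality of $\gamma$. For $c=0$ the same lemma gives uniqueness, so (a) holds.

To obtain (iii$'$), let $\psi_2$ be the second order Taylor polynomial of $\psi$ at $0$. For $k\in\N$ take $j=d+1$ and
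\[
\xi_k(y,z):=\big(\psi_2(y)+k^{-1}(|y|^2+z^2)T_0,\ z\big).
\]
The projection of $\xi_k(y,z)+cT$ differs from $\psi(y)$ by $\big(c+k^{-1}(|y|^2+z^2)\big)T_0+o(|y|^2)$. It thus lies in $I^+(S)$ whenever $(y,z,c)\ne0$ is small and $c\ge0$. Since $q\notin I^+(S)$, a causal curve from $P$ to $\hat q$ has to start at $\hat p$. So (a) holds again, with $r_0$ depending on $k$.

In both cases let $\sigma_k$ be the geodesic given by the lemma for $\delta=1/k$ and some $\eps_k<1/k$. Then
\begin{equation}\label{eq:small}
\int_0^1\E_{\eps_k}(\pi\sigma_k(t))\,dt\to0 .
\end{equation}
By \eqref{eq:param}, the $\sigma_k$ are bounded in $C^2$ and $\dot\sigma_k^0$ is bounded away from zero. So a subsequence converges in $C^1$, and the limit is a reparametrisation of $\hat\gamma$. In particular, the three differences in Lemma \ref{lem:twist}(ii) tend to zero uniformly along $\sigma_k$.

Parallel fields as in (ii) are uniformly bounded and equi-Lipschitz, so they converge along a subsequence. Up to errors that tend to zero uniformly, $\dot\sigma_k$ and the $E^k_i$ solve the equations of parallel transport for the product $g_{\eps_k}+dz^2$. Hence the $z$-components of their limits are constant. The $\hat g$-scalar products of the limits are constant too, and therefore so are the $g$-scalar products of their projections. By Lemma \ref{lem:reg}(i) and Remark \ref{rem:closure}, applied to the whole tuple, the projections satisfy the differential inclusion in Definition \ref{def:geod}. This proves (i) and the first part of (ii). For $c'<c$, Lemmas \ref{lem:transfer} and \ref{lem:twist}(ii) give
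\[
\Q[\hat g_k](\dot\sigma_k,E^k_1,\dots,E^k_l)\ge c'-C\,\E_{\eps_k}(\pi\sigma_k)-o(1)
\]
uniformly on $J$. With \eqref{eq:small} and $c'\to c$, the second part of (ii) follows.

Lemma \ref{lem:segment}(ii) gives (iii), or the first sentence of (iii$'$), where $\Sigma^k$ is a translate of a piece of the image of $\xi_k$. At the foot point of $\sigma_k$, the coordinate vectors of $\xi_k$ tend to $(e_1,0),\dots,(e_d,0),\partial_z$, which are $\hat g$-orthonormal because $A$ vanishes at $p$. Orthonormalising gives $e_i^k=D\xi_k(a^k_i)$, with $a_i^k$ tending to the standard basis. The quantity in (iii$'$) equals
\[
\hat g_k\big(\dot\sigma_k(0),\,D^2\xi_k(a^k_i,a^k_i)+\Gamma[\hat g_k](e^k_i,e^k_i)\big).
\]
Here $D^2\xi_k$ tends to the Hessian of $(y,z)\mapsto(\psi_2(y),z)$. Along a subsequence, $\Gamma[g_{\eps_k}](\pi\sigma_k(0))$ tends to some $\Gamma\in\G(p)$. This gives the stated limits.
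\end{proof}

We may apply one affine change of parameter to all $\sigma_k$, and will do so to normalise $\gamma_*$. The absence of focal points enters through the index inequality \cite[Prop.\ 10.41]{ON83}. Let $\sigma:[t_1,t_2]\to\hat U$ be a $\hat g_k$-null geodesic that starts normally from a spacelike submanifold $\Sigma$, possibly a point, and has no focal points. Then
\begin{equation}\label{eq:index}
\hat g_k\big(\dot\sigma,\II(W,W)\big)\big|_{t_1}+\int_{t_1}^{t_2}\RR_1[\hat g_k](\dot\sigma,W)\,dt\le\int_{t_1}^{t_2}\hat g_k(\nabla_{\dot\sigma}W,\nabla_{\dot\sigma}W)\,dt
\end{equation}
for all piecewise smooth $W\perp\dot\sigma$ with $W(t_1)$ tangent to $\Sigma$ and $W(t_2)=0$. Since $\dim\hat U=n+1$, any $n-1$ orthonormal vectors $E_i\perp\dot\sigma$ satisfy
\begin{equation}\label{eq:trace}
\RR_{n-1}[\hat g_k](\dot\sigma,E_1,\dots,E_{n-1})=\Ric[\hat g_k](\dot\sigma).
\end{equation}

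\section{No lines}\label{sec:lines}

We show that the energy and genericity conditions make every line incomplete. Proposition \ref{prop:approx} parametrises each compact segment separately, so we first explain how to pass to the whole curve.

\begin{Lemma}\label{lem:param}
Let $I$ be $\R$ or $[0,\infty)$ and let $\gamma:I\to M$ be a causal $C^1$-curve parametrised by $h$-arclength. Let $b\in(0,\infty]$. Suppose that for infinitely many $j\in\N$ there is a $C^1$-function $\lambda_j\le b$ on $I\cap[-j,j]$ with $\lambda_j'>0$, $\lambda_j(0)=0$ and $\lambda_j'(0)=1$, such that $\gamma_j:=\gamma\circ\lambda_j^{-1}$ is a geodesic. Then $\gamma$ has a geodesic parametrisation whose parameter is bounded above by $b$.
\end{Lemma}

\begin{proof}
Locally $|\ddot\gamma_j|\le C|\dot\gamma_j|^2$, and $1/\lambda_j'=\|\dot\gamma_j\|_h\circ\lambda_j$. So the functions $\log\lambda_j'$ are equi-Lipschitz on compact intervals. A subsequence of the $\lambda_j$ thus converges in $C^1_{\mathrm{loc}}(I)$ to some $\lambda\le b$ with $\lambda'>0$. Then $\gamma_j\to\gamma\circ\lambda^{-1}$ in $C^1_{\mathrm{loc}}$. The limit is a geodesic by Remark \ref{rem:closure}, because $\G$ has closed graph.
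\end{proof}

\begin{Theorem}(Generic lines are incomplete)\label{thm:lines}

\noindent Let $\gamma$ be a timelike or null line in a Lipschitz spacetime. Suppose that $\low\Ric(\dot\gamma)\ge0$ and that the genericity condition holds along $\gamma$. Then $\gamma$ can be parametrised as an incomplete geodesic.
\end{Theorem}

\begin{proof}
Parametrise $\gamma:\R\to M$ by $h$-arclength so that $u:=\dot\gamma(0)$ is generic. There are $c>0$ and a unit spacelike $v\perp u$ such that
\begin{equation}\label{eq:gen}
\low\Ric(u)>c\qquad\text{or}\qquad\low{\pm\RR_1}(u,v)>c\quad\text{for one of the signs.}
\end{equation}
In the first case $v$ is arbitrary. Lower values are lower semicontinuous and $\G$ is locally bounded. So there is $r>0$ with $cr^2\le4$ and the following property: for every geodesic $\gamma_*$ with $\dot\gamma_*(0)=u$ and every parallel field $E$ with $E(0)=v$, the same inequality as in \eqref{eq:gen} holds at $(\dot\gamma_*(t),E(t))$ for $|t|\le r$.

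Fix $j\in\N$ and apply Proposition \ref{prop:approx} to $\gamma|_{[-j,j]}$. Normalise the parameter so that $\gamma_*$ is defined on $[-a,b]$, with $0$ corresponding to $0$ and $\dot\gamma_*(0)=u$. We claim that
\begin{equation}\label{eq:bound}
\min(a,b)\le r+\frac{16(n-1)}{c^2r^3}.
\end{equation}
The right hand side does not depend on $j$. So the theorem follows from \eqref{eq:bound} and Lemma \ref{lem:param} or its time dual.

To prove \eqref{eq:bound} we may assume $a,b>r$. Since $A$ vanishes on $\gamma$, the vector $(v,0)$ is a $\hat g$-unit vector orthogonal to $\hat\gamma$. So we can choose parallel orthonormal fields $E^k_1,\dots,E^k_{n-1}\perp\dot\sigma_k$ with $E_1^k(0)\to(v,0)$. Let $f$ be equal to $1$ on $[-r,r]$, zero at $-a$ and $b$, and affine on $[-a,-r]$ and $[r,b]$. Let $\chi(t):=\max(1-|t|/r,0)$ and $|s|\le1$. We insert $(f+s\chi)E_1^k$ and $fE^k_2,\dots,fE^k_{n-1}$ into \eqref{eq:index} and add. By \eqref{eq:trace} and $\dot f\dot\chi=0$ this gives
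\begin{equation}\label{eq:sum}
\int_{-a}^bf^2\,\Ric[\hat g_k](\dot\sigma_k)\,dt+\int_{-r}^r(2s\chi+s^2\chi^2)\,\RR_1[\hat g_k](\dot\sigma_k,E_1^k)\,dt\le D+\frac{2s^2}r,
\end{equation}
where $D:=(n-1)\big(\frac1{a-r}+\frac1{b-r}\big)$. We now let $k\to\infty$, using Proposition \ref{prop:approx}(ii).

In the first case of \eqref{eq:gen}, $s=0$ gives $D\ge2cr\ge c^2r^3/8$. In the second case take $s=\pm cr^2/4$, with the sign from \eqref{eq:gen}. Then $\pm(2s\chi+s^2\chi^2)\ge|s|\chi$. So the lower limits of the two integrals in \eqref{eq:sum} are at least $0$ and $c|s|r$, respectively, and
\[
D\ge c|s|r-\frac{2s^2}{r}=\frac{c^2r^3}8 .
\]
As $D\le2(n-1)/(\min(a,b)-r)$, this proves \eqref{eq:bound}.
\end{proof}

\section{Initial conditions}\label{sec:initial}

Let $S$ be a spacelike $C^2$-submanifold of dimension $1\le d\le n-2$. Parametrise it near $p=\psi(0)$ with $e_i=\partial_i\psi(0)$ orthonormal. We define the \emph{lower convergence} of $\nu\in T_pM$ by
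\[
\kk_S(\nu):=\min_{\Gamma\in\G(p)}\ \frac1d\sum_{i=1}^dg\Big(\nu,\mathrm{nor}\big(\partial_i^2\psi(0)+\Gamma(e_i,e_i)\big)\Big).
\]
It depends neither on the chart nor on $\psi$. For $g\in C^1$ it is the usual convergence $g(H_S,\nu)$, where $H_S$ is the mean curvature vector. Like the mean curvature bounds of \cite{CGHKS}, it takes into account the connection near $S$.

\begin{definition}(Tidal condition)\label{def:tidal}

\noindent Let $\nu$ be a future null normal to $S$ at $p$ with $\kk_S(\nu)>0$. Consider any geodesic $\gamma$ with $\dot\gamma(0)=\nu$, and any parallel fields $E_1,\dots,E_d$ along it that start as an orthonormal basis of $T_pS$. The \emph{tidal condition} holds at $\nu$ if, for all such choices, $\low{\RR_d}(\dot\gamma,E_1,\dots,E_d)\ge0$ at all $t\in[0,1/\kk_S(\nu)]$ in the domain of $\gamma$.
\end{definition}

This is the curvature condition of Galloway and Senovilla \cite{GS}. For $g\in C^1$ it follows from the condition in \cite[Props.\ 5.5, 5.10]{KOSS}, which gives the same inequality on a longer interval. As in \cite{GGKS,KOSS}, trapping is defined by means of support submanifolds.

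\begin{definition}(Trapped submanifolds and points)\label{def:trapped}
\begin{enumerate}
\item A nonempty compact $C^0$-submanifold $S$ without boundary, of codimension $2\le m<n$, is \emph{future trapped} if each $p\in S$ lies on a spacelike $C^2$-submanifold $\tilde S\subseteq J^+(S)$ of codimension $m$ with $\kk_{\tilde S}(\nu)>0$ for all future null normals $\nu$ at $p$. It \emph{satisfies the tidal condition} if $\tilde S$ can be chosen so that, in addition, the tidal condition holds at all these $\nu$.
\item A point $p$ is \emph{future trapped} if for every future inextendible null geodesic $\gamma$ starting at $p$ there are a parameter $t$ and a spacelike $C^2$-submanifold $\tilde S\subseteq J^+(p)$ of codimension $2$ with $\gamma(t)\in\tilde S$ and $\kk_{\tilde S}(\dot\gamma(t))>0$.
\end{enumerate}
\end{definition}

The next proof applies the classical index form argument, as in \cite{GS}, to the geodesics $\sigma_k$.

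\begin{Proposition}(Light rays from a submanifold)\label{prop:rays}

\noindent Let $(M,g)$ be a Lipschitz spacetime satisfying the null energy condition. Let $S$ be a spacelike $C^2$-submanifold of dimension $1\le d\le n-2$, and let $\gamma$ be a null $S$-ray with initial vector $\nu$. Then $\nu$ is normal to $S$. Suppose that $\kk_S(\nu)>0$, and that $d=n-2$ or the tidal condition holds at $\nu$. Then $\gamma$ can be parametrised as a future incomplete null geodesic.
\end{Proposition}

\begin{proof}
Parametrise $\gamma$ by $h$-arclength, so that $\|\nu\|_h=1$, and put $\kappa:=\kk_S(\nu)$. Fix $j\in\N$ and apply Proposition \ref{prop:approx} with (iii$'$) to $\gamma|_{[0,j]}$. Normalise the parameter so that $\gamma_*$ is defined on $[0,b_j]$ and $\dot\gamma_*(0)=\nu$. Since $\dot\sigma_k(0)\perp e^k_i$, we have $\nu\perp e_i$, which is the first claim. For the second it suffices, by Lemma \ref{lem:param}, to show that $b_j\le2/\kappa$.

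Let $E_i^k$ be the parallel translate of $e^k_i$ along $\sigma_k$. For $0<b\le b_j$ put $f(t):=\max(1-t/b,0)$ and insert $W=fE^k_i$ into \eqref{eq:index}. The right hand side is $1/b$. By (iii$'$), the sum of the boundary terms over $i\le d$, and also over $i\le d+1$, has a limit that is at least $d\kappa$.

If $d=n-2$, take $b=b_j$ and sum over $i\le d+1=n-1$. By \eqref{eq:trace} and Proposition \ref{prop:approx}(ii), the curvature integral has nonnegative lower limit. So $(n-2)\kappa\le(n-1)/b_j$, and $b_j\le2/\kappa$.

If the tidal condition holds, suppose that $b_j>1/\kappa$. Along a subsequence, the projections of $E^k_1,\dots,E^k_d$ converge to parallel fields $E_i$ with $E_i(0)=e_i$. Thus $\low{\RR_d}(\dot\gamma_*,E_1,\dots,E_d)\ge0$ on $[0,1/\kappa]$. By lower semicontinuity, this quantity is at least $-1$ on $[1/\kappa,b]$ if $b=1/\kappa+\eta$ and $\eta>0$ is small. Summing over $i\le d$ and letting $k\to\infty$ gives
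\[
\frac{d\kappa\eta}{b}=d\kappa-\frac db\le\int_{1/\kappa}^bf^2\,dt=\frac{\eta^3}{3b^2},
\]
which is false for small $\eta$. Hence $b_j\le1/\kappa$.
\end{proof}

\begin{Corollary}\label{cor:trapped}
Let $(M,g)$ be a Lipschitz spacetime satisfying the null energy condition. Let $S$ be a future trapped point, a future trapped submanifold of codimension $2$, or a future trapped submanifold satisfying the tidal condition. If there is a null $S$-ray, then there is a future incomplete maximising null geodesic.
\end{Corollary}

\begin{proof}
Let $\gamma$ be a null $S$-ray. If $\gamma(t)\in\tilde S\subseteq J^+(S)$, then $I^+(\tilde S)\subseteq I^+(S)$, so the part of $\gamma$ from $t$ on is a null $\tilde S$-ray. For a trapped submanifold, apply Proposition \ref{prop:rays} to the support submanifold at the initial point of $\gamma$. For a trapped point, first parametrise $\gamma$ as a geodesic, using Proposition \ref{prop:approx}(i) and Lemma \ref{lem:param} with $b=\infty$. Then apply Proposition \ref{prop:rays} to the submanifold given by Definition \ref{def:trapped}(ii).
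\end{proof}

\section{The main result}\label{sec:main}

We begin with the causal part of the theorem. It is due to Hawking and Penrose \cite{HP} in the smooth case; see \cite[Thm.\ 6.2]{KOSS} for $C^1$-metrics and \cite[Sec.\ 2.15]{Min} for related results on cone structures. We give a shortened form of the classical argument that uses only (C1) and (C2). A sequence is said to \emph{diverge} if it eventually leaves every compact set.

\begin{Theorem}\label{thm:causal}
Let $(M,g)$ be a chronological Lipschitz spacetime and let $S\subseteq M$ be nonempty and compact. Then $M$ contains a line or a null $S$-ray.
\end{Theorem}

\begin{proof}
Suppose that it contains neither. Write $I:=I^+(S)$, and let $C:=C^+(S)$ be as in Definition \ref{def:C}. By Lemma \ref{lem:escape} there is a diverging sequence in $I\setminus C$. Timelike curves from $S$ to these points avoid the open set $I^+(C)$, by Lemma \ref{lem:C}(i). So they have a future inextendible limit curve $\alpha$ that starts on $S$ and avoids $I^+(C)$. Hence the open set $Q:=I^-(\alpha)$ is disjoint from $C$. Since $\alpha$ is not a null $S$-ray, it eventually lies in $I$. In particular $Q\cap I\ne\emptyset$.

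Let $F$ be the closure of $Q\cap\partial I$. It is compact by Lemma \ref{lem:C}(iii) and (iv). It is also nonempty: a past inextendible timelike curve ending in $Q\cap I$ stays in $Q$, and it leaves $\overline I$ because $Q\cap C=\emptyset$.

The time dual of Lemma \ref{lem:escape} gives a diverging sequence $y_k\in I^-(F)\setminus C^-(F)$. From $F\subseteq\overline Q$ we get $y_k\in Q$, and from $F\cap I=\emptyset$ we get $y_k\notin\overline I$. All sufficiently late points of $\alpha$ lie in the open set $I\cap I^+(y_k)$, and they diverge by Lemma \ref{lem:imprison}. So we can choose a diverging sequence $x_k\in Q\cap I\cap I^+(y_k)$.

Every causal curve from $y_k$ to $x_k$ lies in $Q$ and meets $\partial I$, hence meets $F$. Before such a meeting point it lies in $\overline{I^-(F)}$, and afterwards in $\overline I$. Since $y_k\notin C^-(F)$ and $x_k\notin C$, Lemma \ref{lem:C}(ii) and its time dual bound its $h$-length by a constant that depends only on $k$. By (C2) there is a maximiser $\gamma_k$ from $y_k$ to $x_k$. Parametrise it by $h$-arclength with $\gamma_k(0)\in F$. As both endpoints diverge, a subsequence converges to an inextendible causal curve $\gamma:\R\to M$. For $s<t$, (C1) and (C2) give
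\[
L(\gamma|_{[s,t]})\ge\limsup_k d_g(\gamma_k(s),\gamma_k(t))\ge d_g(\gamma(s),\gamma(t)).
\]
So $\gamma$ is a line, a contradiction.
\end{proof}

\begin{Theorem}(The Hawking--Penrose theorem for Lipschitz metrics)\label{thm:main}

\noindent Let $(M,g)$ be a Lipschitz spacetime of dimension $n\ge3$. Assume:
\begin{enumerate}
\item There are no closed timelike curves.
\item The timelike and null energy conditions hold.
\item The genericity condition holds along every line.
\item $M$ contains at least one of the following:
\begin{enumerate}
\item a nonempty compact achronal set without edge,
\item a future trapped point,
\item a future trapped $C^0$-submanifold of codimension $2$,
\item a future trapped $C^0$-submanifold of codimension $2<m<n$ that satisfies the tidal condition.
\end{enumerate}
\end{enumerate}
Then $(M,g)$ is causally geodesically incomplete. More precisely, it contains an incomplete causal geodesic that is maximising between any two of its points.
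\end{Theorem}

\begin{proof}
If $M$ contains a line, apply Theorem \ref{thm:lines}. Otherwise let $S$ be the compact set from (iv). By Theorem \ref{thm:causal} there is a null $S$-ray. In case (a) it would stay in $S$ by Lemma \ref{lem:edge}, which contradicts Lemma \ref{lem:imprison}. In cases (b)--(d), Corollary \ref{cor:trapped} applies.
\end{proof}

For $g\in C^1$, every line is an inextendible geodesic up to parametrisation. By Remark \ref{rem:compare} and the comments in Section \ref{sec:initial}, we therefore have in particular:

\begin{Corollary}
The $C^1$-Hawking--Penrose theorem \cite[Thm.\ 6.3]{KOSS} holds without the assumption of maximal causal non-branching, and with chronology in place of causality.
\end{Corollary}

Corollary \ref{cor:trapped} uses only the null energy condition. It can thus be combined with the topological argument of Penrose \cite{P65}.

\begin{Theorem}(The Penrose theorem for Lipschitz metrics)\label{thm:penrose}

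\noindent Let $(M,g)$ be a Lipschitz spacetime that satisfies the null energy condition and has a noncompact Cauchy hypersurface. If $M$ contains a future trapped $C^0$-submanifold $S$ of codimension $2$, then it contains a future incomplete null geodesic.
\end{Theorem}

\begin{proof}
By Corollary \ref{cor:trapped} it suffices to find a null $S$-ray. Suppose that there is none. The spacetime is globally hyperbolic, so it is causal and $J^+(S)$ is closed \cite{S16}. Hence $B:=\partial I^+(S)=J^+(S)\setminus I^+(S)$ is compact by Lemma \ref{lem:C}(iv). It is nonempty, since $S\subseteq I^+(S)$ would produce a closed timelike curve by compactness of $S$. It is an achronal topological hypersurface; the proof in \cite[Cor.\ 14.27]{ON83} only needs (C1). The flow of a smooth timelike vector field maps $B$ continuously and injectively into the Cauchy hypersurface. The image is compact, and it is open by invariance of domain. This is impossible, as the Cauchy hypersurface is connected and noncompact.
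\end{proof}

\appendix

\section{Appendix: Causality results in Lipschitz spacetimes}\label{app:caus}

We rely on the following known properties of Lipschitz spacetimes.
\begin{enumerate}
\item[(C1)] The relation $\ll$ is open, and $p\le q\ll r$ or $p\ll q\le r$ implies $p\ll r$. We have $p\ll q$ if and only if a piecewise smooth timelike curve joins $p$ to $q$, if and only if $d_g(p,q)>0$. The function $d_g$ is lower semicontinuous. See \cite[Sec.\ 1]{CG} and \cite[Sec.\ 5.1]{KS}.
\item[(C2)] Let $\gamma_k$ be causal curves parametrised by $h$-arclength, with $\gamma_k(0)$ in a compact set. Then a subsequence converges locally uniformly to a causal curve or to a point. The limit is inextendible in each direction in which the parameter intervals become unbounded. On compact intervals, $L$ is upper semicontinuous under this convergence. See \cite[Thm.\ 1.6]{CG} and \cite[Thms.\ 1.5, 6.3]{S16}.
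\item[(C3)] A maximising causal curve has a regular $C^{1,1}$-parametrisation, and its tangent is everywhere timelike or everywhere null. See \cite[Thm.\ 1.1, Prop.\ 1.2]{LLS}.
\end{enumerate}

\begin{Lemma}\label{lem:imprison}
Let $(M,g)$ be chronological and without lines. Then every future or past inextendible causal curve eventually leaves every compact set for good.
\end{Lemma}

\begin{proof}
Let $\gamma$ be future inextendible and parametrised by $h$-arclength, and suppose that $\gamma(t_k)$ converges for some $t_k\to\infty$. After passing to a subsequence, the curves $\gamma(t_k+\cdot)$ converge to an inextendible causal curve $\sigma$. It is not a line, hence not achronal, so $\sigma(s)\ll\sigma(t)$ for some $s,t$. For large $k$ and much larger $j$ we obtain $\gamma(t_j+s)\ll\gamma(t_k+t)\le\gamma(t_j+s)$, which contradicts chronology.
\end{proof}

\begin{definition}\label{def:C}
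For a nonempty compact set $S$, let $C^+(S)$ be the set of future endpoints of past inextendible causal curves contained in $\overline{I^+(S)}$. The set $C^-(S)$ is defined time dually.
\end{definition}

\begin{Lemma}\label{lem:C}
With $I=I^+(S)$ and $C=C^+(S)$, the following hold.
\begin{enumerate}
\item $J^+(C)\subseteq C$ and $I^+(C)\subseteq I$.
\item If $x\notin C$, then the causal curves in $\overline I$ that end at $x$ have bounded $h$-length.
\item $\overline I\setminus C\subseteq J^+(S)$.
\item If there is no null $S$-ray, then $J^+(S)\setminus I$ is relatively compact.
\end{enumerate}
\end{Lemma}

\begin{proof}
By (C1), $J^+(\overline I)\subseteq\overline I$ and $I^+(\overline I)\subseteq I$, which gives (i). If (ii) failed, a limit curve would show that $x\in C$. For (iii), join $S$ by timelike curves to points that tend to $x\in\overline I\setminus C$. Their $h$-lengths are bounded for the same reason, so a limit curve gives $x\in J^+(S)$. For (iv), causal curves from $S$ to a diverging sequence in $J^+(S)\setminus I$ would avoid the open set $I$, and a limit curve would be a null $S$-ray.
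\end{proof}

The next proof adapts that of \cite[Lem.\ 8.2.1]{HE}.

\begin{Lemma}\label{lem:escape}
Let $(M,g)$ be chronological and without lines, and let $S$ be nonempty and compact. Then $I^+(S)\setminus C^+(S)$ is not relatively compact.
\end{Lemma}

\begin{proof}
With $I$ and $C$ as above, suppose that $S\cup\overline{I\setminus C}$ has a compact neighbourhood $K$. By Lemma \ref{lem:imprison}, $I$ is not relatively compact, so $O:=I^+(C)$ is nonempty. We show that from any $x\in O$ there is a past directed timelike curve of $h$-length at least $1$ that ends in $O\cap K$. Iterating this gives a past inextendible curve that returns to $K$ infinitely often, contrary to Lemma \ref{lem:imprison}.

Let $y\in C$ with $y\ll x$. The curve that witnesses $y\in C$ lies in $C$ and leaves every compact set. So it contains a point $y'\ll x$ at $h$-distance greater than $1$ from $x$. On a timelike curve from $y'$ to $x$ we find $x'\in O\subseteq I$ at distance $1$ from $x$. Now follow a timelike curve from $x'$ back to $S$. If it stays in $O$, it ends in $O\cap K$. Otherwise let $w$ be its first point outside $O$. Either $w\in S$, or the points just beyond $w$ lie in $I\setminus C$, because $w\notin I^+(C)$. In both cases $w\in K^\circ$, so the points just before $w$ lie in $O\cap K$.
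\end{proof}

\begin{Lemma}\label{lem:edge}
If $S$ is closed, achronal and without edge, then every null $S$-ray is contained in $S$.
\end{Lemma}

\begin{proof}
Each $x\in S$ has a neighbourhood $W$ in which every timelike curve from $I_W^-(x)$ to $I_W^+(x)$ meets $S$. All points near $x$ lie on such a curve, hence in $I^-(S)\cup S\cup I^+(S)$. A null $S$-ray avoids $I^+(S)$ by definition, and it avoids $I^-(S)$ by achronality and (C1). So the set of parameters at which it lies in $S$ is nonempty, open and closed.
\end{proof}

\section{Appendix: Coordinates along a causal curve}

In a chronological spacetime a maximiser need not be injective. We therefore work with a local diffeomorphism instead of a chart.

\begin{Lemma}\label{lem:tube}
Let $\gamma:[a,b]\to M$ be a regular causal $C^1$-curve. There are an open set $U\subseteq\R^n$, a smooth local diffeomorphism $\Psi:U\to M$ with relatively compact image, and a $C^1$-curve $\tilde\gamma$ in $U$ with $\Psi\circ\tilde\gamma=\gamma$, such that $dx^0$ is positive on the future causal vectors of $\Psi^*g$.
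\end{Lemma}

\begin{proof}
Extend $\gamma$ slightly as a $C^1$-curve, and choose $C^1$-vector fields $Y_1,\dots,Y_{n-1}$ along it that span spacelike hyperplanes. The map
\[
\Psi_0(x):=\exp^h_{\gamma(x^0)}\Big(\sum_{i=1}^{n-1}x^iY_i(x^0)\Big)
\]
is $C^1$. Along $[a,b]\times\{0\}$ its differential is invertible. There the covector $dx^0\circ(d\Psi_0)^{-1}$ has spacelike kernel and equals $1$ on $\dot\gamma$, so it is positive on the future cone. Both properties hold on a compact neighbourhood of $[a,b]\times\{0\}$, whose interior we call $U$. They persist for any smooth $\Psi$ that is sufficiently $C^1$-close to $\Psi_0$. By the inverse function theorem there is $r>0$ such that, for all $\Psi$ close enough to $\Psi_0$ and all $t\in[a,b]$, the map $\Psi$ is injective on $B_{2r}((t,0))$ and $\gamma(t)\in\Psi(B_r((t,0)))$. Let $\tilde\gamma(t)$ be the preimage of $\gamma(t)$ in this ball. Locally $\tilde\gamma$ is the composition of $\gamma$ with a local inverse of $\Psi$, so it is $C^1$.
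\end{proof}

\end{document}
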